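\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\x{\times}
\def\but{\setminus}
\def\phi{\varphi}
\def\eps{\varepsilon}
\renewcommand{\:}{\colon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}P}
\def\T{\mathcal{T}}
\DeclareMathOperator{\g}{g}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{The genus of skeleta of simplexes and of their joins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The genus of a compact $k$-polyhedron is the least $g$ such that it PL embeds in the connected sum of $g$ copies of $S^k\x S^k$.
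We prove that for each $k$ the genus of the $k$-skeleton of the simplex with $n$ vertices is asymptotic to $\frac{(k+1)!}{(2k+2)!}\,n^{k+1}$.
Thus K\"uhnel's generalized Heawood inequality is asymptotically sharp in every dimension.
The embeddings come from planar trees and abelian branched covers of $\CP^k$.

We also find the asymptotics of the genus of every join of such skeleta, and its exact value for infinitely many joins in each dimension.
For instance, the join of $k+1$ sets of even cardinalities $n_i$ has genus $\prod\frac{n_i-2}2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $K_n^k$ be the $k$-skeleton of the simplex with $n$ vertices.
By the work of van Kampen, Flores and Gr\"unbaum \cite{Gr}, a $k$-dimensional join $K_{n_1}^{k_1}*\dots*K_{n_r}^{k_r}$ fails to embed in $S^{2k}$ once $n_i\ge 2k_i+3$ for all $i$.
When $k=1$, one knows exactly how many handles have to be added to the sphere.
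The complete graph $K_n^1$ needs $\lceil(n-3)(n-4)/12\rceil$ handles, by the Ringel--Youngs solution of Heawood's map color problem \cite{RY}, and $K_m^0*K_n^0$ needs $\lceil(m-2)(n-2)/4\rceil$ handles, by a theorem of Ringel \cite{Ri}.

To pose the same problem for all $k$, let $W_g=W_g^{2k}$ be the connected sum of $g$ copies of $S^k\x S^k$.
(So $W_0=S^{2k}$, and $W_g^0$ consists of $2g+2$ points.)
The {\it genus} $\g(P)$ of a compact $k$-polyhedron $P$ is the least $g$ such that $P$ PL embeds in $W_g^{2k}$.
For $n\ge 2k+2$ let
\[h(n,k)=\binom{n-k-2}{k+1}\bigg/\binom{2k+2}{k+1}.\]
K\"uhnel \cite{Ku} conjectured that $b_k(M)\ge 2h(n,k)$ for every closed $(k-1)$-connected $2k$-manifold $M$ that contains $K_n^k$; in particular, $\g(K_n^k)\ge h(n,k)$.
Bounds linear and quadratic in $n$ were obtained in \cite{G+}, \cite{PT} and \cite{DS}, and Adiprasito \cite{Ad} proved K\"uhnel's inequality for PL embeddings.

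Much less is known about the existence of embeddings.
Equality holds when $K_n^k$ is the $k$-skeleton of a triangulation of $M$, as in the $9$-vertex $\CP^2$ and the $16$-vertex K3 surface \cite{CK}.
But for each $k\ge2$ only finitely many such triangulations seem to be known.
In general one can spend one handle on each $k$-simplex, which exceeds $h(n,k)$ by a factor of about $\binom{2k+2}{k+1}$.
Our main result closes this gap.

\begin{mainthm}\label{t1}
For each $k\ge 1$,
\[\g(K_n^k)=\big(1+o(1)\big)\,h(n,k)=\big(1+o(1)\big)\,\frac{(k+1)!}{(2k+2)!}\,n^{k+1}\qquad\text{as }n\to\infty.\]
\end{mainthm}

For example, the $2$-skeleton of the simplex with $n$ vertices PL embeds in the connected sum of about $n^3/120$ copies of $S^2\x S^2$.
No other $4$-manifold does asymptotically better, by the following bound.

\begin{mainthm}\label{t2}
Let $K=K_{n_1}^{k_1}*\dots*K_{n_r}^{k_r}$, where $n_i\ge 2k_i+2$, and let $k=\dim K\ge1$.
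If $K$ topologically embeds in a closed connected PL $2k$-manifold $M$, then
\[b_k(M;\Z/2)\ge 2\prod_{i=1}^r h(n_i,k_i).\]
\end{mainthm}

For $r=1$ and PL embeddings this is Adiprasito's theorem.
Our proof is independent of his, but borrows the idea of anisotropy in characteristic $2$ from Papadakis and Petrotou \cite{PP} (see also \cite{APP}, \cite{KX}).
For joins of finite sets, a bound quadratic in the number of vertices is given in \cite{DS}.

\begin{mainthm}\label{t3}
$\g(P*Q)\le\g(P)\g(Q)$ for all nonempty compact polyhedra $P$ and $Q$.
\end{mainthm}

Since $\g(K_n^0)=\lceil h(n,0)\rceil$ and $\g(K_n^1)=\lceil h(n,1)\rceil$, the three theorems together yield

\begin{maincor}\label{t4}
Let $K$ be as in Theorem \ref{t2}.

(a) If the $k_i$ are fixed and all $n_i\to\infty$, then $\g(K)=\big(1+o(1)\big)\prod h(n_i,k_i)$.

(b) Suppose that for each $i$ either $k_i=0$ and $n_i$ is even, or $k_i=1$ and $n_i\equiv 0,3,4,7\pmod{12}$.
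Then $\g(K)=\prod h(n_i,k_i)$.
\end{maincor}

\begin{remark}
The inequality in Theorem \ref{t3} can be strict: Parsa \cite{Pa} found polyhedra $P$ with $\g(P)>0$ and $\g(P*P)=0$ (see \cite{Me} for a geometric proof).
By Corollary \ref{t4} there is asymptotically no such loss for skeleta of simplexes.
\end{remark}

The main work is the upper bound in Theorem \ref{t1}.
It rests on the following coincidence.
The space of configurations of $k+2$ distinct points in $\C$, up to affine maps, is a $2k$-manifold of Euler characteristic $(-1)^kk!$.
It contains a $k$-simplex for each planar tree with $k+2$ labelled vertices, and there are $k!\binom{2k+1}k$ such trees.
The ratio $\binom{2k+1}{k}$ is exactly the number of $k$-simplexes per unit of $b_k$ that K\"uhnel's inequality allows.
We pass to large abelian covers, where these simplexes are determined by their vertices and all other contributions are negligible, and then pack copies of the resulting complex into $K_n^k$.
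Hypergraph packings were used in a similar way for the genus of random graphs \cite{AG}, \cite{RT}.

\begin{remark}
We obtain no explicit error term in Theorem \ref{t1}, and we do not know whether $\g(K_n^k)=\lceil h(n,k)\rceil$ for all large $n$ when $k\ge2$.
\end{remark}

\section{Background and an easy theorem}\label{background}

A map of a simplicial complex is an {\it almost embedding} if disjoint simplexes have disjoint images.
Let $K$ be a finite $k$-dimensional complex and $M$ a connected PL $2k$-manifold.
For a generic PL map $f\:K\to M$, the intersection numbers $c_f(\sigma,\tau)=f\sigma\cdot f\tau$ of disjoint $k$-simplexes form an equivariant cocycle on the deleted product of $K$.
The coefficients are $\Z/2$, or $\Z$ if $M$ is oriented.
The equivariant cohomology class of $c_f$ depends only on the homotopy class of $f$, and so it vanishes if $f$ is homotopic to an almost embedding.
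We refer to \cite{PT} and \cite{Sk} for these facts and for the next two statements.

\begin{lemma}\label{cocycle}
Let $k\ge2$ and let $f_0\:K\to\R^{2k}\subset M$ be a generic map.

(a) Given a spherical class $y_\sigma\in H_k(M)$ for each $k$-simplex $\sigma$, there is a generic map $f\:K\to M$ with $c_f(\sigma,\tau)=c_{f_0}(\sigma,\tau)+y_\sigma\cdot y_\tau$.

(b) If $K$ is $(k-1)$-connected, every map $K\to M$ is homotopic to such an $f$.
\end{lemma}

\begin{proof}
For (a), represent the $y_\sigma$ by generic singular spheres outside a ball containing $f_0(K)$, and tube them to the $f_0(\sigma)$ along generic arcs.
In (b), the $(k-1)$-skeleton is null-homotopic in $K$, so the given map can be made to agree with $f_0$ on it.
It then differs from $f_0$ on each $k$-simplex by an element of $\pi_k(M)$.
\end{proof}

\begin{theorem}[van Kampen--Shapiro--Wu for $g=0$; see \cite{PT}, \cite{Sk}]\label{complete}
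If $k\ge3$ and the integral class of $c_f$ vanishes for some generic $f\:K\to W_g$, then $K$ PL embeds in $W_g$.
\end{theorem}

\begin{corollary}\label{standard}
Let $k\ge3$ and let $K$ be $(k-1)$-connected.
Suppose that $K$ almost embeds in a compact connected stably parallelizable $2k$-manifold $M$ whose intersection form vanishes on a subgroup of corank $g$ in $H_k(M)$.
Then $\g(K)\le g$.
\end{corollary}

\begin{proof}
We may assume that the subgroup is the common kernel of homomorphisms $\lambda_1,\dots,\lambda_g\:H_k(M)\to\Z$ that together map onto $\Z^g$.
As $M$ is stably parallelizable, $x\cdot x$ is always even.
Hence there are homomorphisms $\mu_i\:H_k(M)\to\Z$ with
\[x\cdot y=\sum_{i=1}^g\big(\lambda_i(x)\mu_i(y)+(-1)^k\mu_i(x)\lambda_i(y)\big).\]
They define a homomorphism $H_k(M)\to H_k(W_g)$ that preserves intersection numbers.
By Lemma \ref{cocycle}(b), $c_{f_0}(\sigma,\tau)+y_\sigma\cdot y_\tau$ is a coboundary for some $y_\sigma\in H_k(M)$.
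Apply Lemma \ref{cocycle}(a) to their images in $H_k(W_g)$, and then Theorem \ref{complete}.
\end{proof}

The next lemma is a form of Norman's trick \cite{No}.

\begin{lemma}\label{norman}
Let $k\ge2$, let $Z$ be a finite $k$-dimensional complex of PL balls, and let $f\:Z\to M$ be a map that PL embeds a subcomplex $Z_0$ in the interior of $M$.
If $Z$ has $e$ cells of dimension $k$ outside $Z_0$, then $Z$ PL embeds in $M\#W_e$.
\end{lemma}

\begin{proof}
Put $f$ in general position keeping $Z_0$ fixed.
It then has finitely many transverse double points, each involving one of the $e$ cells.
For each such cell $\sigma$ add a summand $S^k\x S^k$ to $M$ and tube $f(\sigma)$ to $S^k\x pt$.
Parallel copies of $pt\x S^k$ are disjoint spheres, each meeting the image of $Z$ in a single point of $f(\sigma)$.
A double point on $f(\sigma)$ is removed by tubing the other sheet to one of these spheres along an arc in $f(\sigma)$.
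Since $k\ge2$, the arcs can be chosen disjoint.
\end{proof}

\begin{theorem}[Frankl--R\"odl \cite{FR}]\label{packing}
Let $H$ be a finite $k$-dimensional simplicial complex.
Then $K_n^k$ contains copies of $H$, no two with a common $k$-simplex, that cover all but $o(n^{k+1})$ of its $k$-simplexes.
\end{theorem}

This is the theorem on almost perfect matchings, applied to the hypergraph whose vertices are the $k$-simplexes of $K_n^k$ and whose edges are the copies of $H$.
That hypergraph is regular, and its codegrees are $O(1/n)$ times its degree.

We can now prove Theorem \ref{t3}.
The construction is a PL analogue of the Thom--Sebastiani sum; for two finite sets it gives Lawson's surfaces in $S^3$ \cite{La}.

\begin{proof}[Proof of Theorem \ref{t3}]
Let us say that a complex $A$ is of {\it type $(k,g)$} if it is the union of a collapsible subcomplex $A_0$ of dimension $\le k$ and $g$ open $k$-simplexes.
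An example is a wedge of $g$ spheres $S^k$.
A regular neighborhood of such an $A$ in $S^{2k+1}$ is a ball with $g$ handles of index $k$, and its boundary is $W_g^{2k}$.
This is clear for $k\le1$.
For $k\ge 2$ the attaching spheres form a trivial link in $S^{2k}$ by general position.
So the neighborhood is a boundary connected sum of regular neighborhoods of $k$-spheres in $S^{2k+1}$, and these spheres are unknotted by Zeeman's theorem.

Let $P\subset W_g^{2k}$ and $Q\subset W_{g'}^{2l}$, where $k=\dim P$ and $l=\dim Q$.
Take full subcomplexes $A$ and $B$ of types $(k,g)$ and $(l,g')$ in some triangulations of $S^{2k+1}$ and $S^{2l+1}$.
Let $\phi\:S^{2k+1}\to\R$ be linear on simplexes, equal to $1$ at the vertices of $A$ and to $-1$ at the other vertices, and define $\psi$ similarly using $B$.
Then $\phi^{-1}(0)\cong W_g^{2k}$ and $\psi^{-1}(0)\cong W_{g'}^{2l}$.

The subcomplex $A*B$ of $S^{2k+1}*S^{2l+1}$ is full, and the function associated with it in the same way is $t\phi+(1-t)\psi$, where $t$ is the join parameter.
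Its zero set contains $\phi^{-1}(0)*\psi^{-1}(0)$, and hence $P*Q$.
It remains to see that $A*B$ is of type $(k+l+1,\,gg')$.
The complement of $A_0*B\cup A*B_0$ in it consists of $gg'$ open simplexes.
If $A_0$ and $B_0$ collapse to vertices $a$ and $b$, then $A_0*B\cup A*B_0$ collapses to $a*B\cup A*b$, and then to the edge $a*b$.
\end{proof}

\section{Planar trees}\label{trees}

We fix $k\ge1$.
Constants implied in the $O$-notation depend only on $k$.

Let us identify $\CP^k$ with the space of tuples $(z_1,\dots,z_{k+2})\in\C^{k+2}$, not all equal, up to the maps $z\mapsto\lambda z+\mu$.
The differences $z_a-z_b$, $a<b$, embed it linearly in $\CP^d$, where $d=\binom{k+2}2-1$.
Let $U\subset\CP^k$ be the complement of the hyperplanes $z_a=z_b$.

A {\it planar tree} is a tree with a cyclic order of the edges at each vertex.
Let $\T$ be the space of planar trees with positive edge lengths of sum $1$, whose vertices are labelled by means of a surjection from $\{1,\dots,k+2\}$.
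Varying the lengths gives an open simplex, and its faces are obtained by contracting edges.
The vertices of this simplex correspond to the edges of the tree, and each of them is the partition of $\{1,\dots,k+2\}$ in two parts cut out by that edge.
So closed simplexes of $\T$ are embedded, although different simplexes may have the same vertices.

The $k$-simplexes of $\T$ are the planar trees with vertex set $\{1,\dots,k+2\}$.
There are $k!/\prod(d_v-1)!$ trees with given degrees $d_v$, and each has $\prod(d_v-1)!$ planar structures.
The number of degree sequences is $\binom{2k+1}k$.
Hence
\begin{equation}\label{count}
\T\text{ has }k!\tbinom{2k+1}{k}\text{ simplexes of dimension }k.
\end{equation}

The following lemma is a special case of the ribbon graph description of moduli spaces (see \cite{Ha}, \cite{Lo}).
We include a proof, since we need it on closed simplexes.

\begin{lemma}\label{strebel}
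There is an embedding $\T\to\CP^k$ such that
\begin{enumerate}
\item $z_a=z_b$ if and only if $a$ and $b$ label the same vertex;
\item reversing all cyclic orders corresponds to complex conjugation.
\end{enumerate}
For $k=2$ it can be chosen semi-algebraic on each simplex.
\end{lemma}

\begin{proof}
Rescale a tree $T\in\T$ to total length $\pi$, and glue the disk $\{|\zeta|\ge1\}\cup\{\infty\}$ to it, isometrically along the walk around $T$.
This gives a Riemann sphere.
We uniformize it so that $\infty$ goes to $\infty$, and let $z_a$ be the position of the vertex labelled $a$.
Then (1) and (2) hold.

The differential $-(d\zeta/\zeta)^2$ descends to $q=-\prod_v(z-z_v)^{d_v-2}dz^2$, where $v$ runs over the vertices of $T$.
Strebel's uniqueness theorem \cite[\S23]{St} says that, for a given finite set of at least two points $z_v$, there is only one quadratic differential that is holomorphic on $\C\but\{z_v\}$, has at most simple poles at the $z_v$ and a double pole with given leading coefficient at $\infty$, and whose closed trajectories around $\infty$ sweep out a dense punctured disk.
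Since $q$ is such a differential and determines the metric tree, our map is injective.

To prove continuity, let $T_i\to T$ in a closed simplex.
Let $\phi_i\:\{|\zeta|\ge1\}\to\C$ be the uniformizing maps, normalized by $\phi_i(\zeta)=\zeta+O(1/\zeta)$, with the walks starting from the same corner at $\zeta=1$.
They are univalent for $|\zeta|>1$, so they send the annulus $1\le|\zeta|\le2$ into a fixed disk.
In this disk, outside the $\delta$-neighborhoods of the vertices, the density $\prod|z-z_v|^{(d_v-2)/2}$ of the metric $|q|^{1/2}$ has a positive lower bound depending only on $\delta$ and $k$.
Hence paths that are short in this metric have uniformly small Euclidean diameter.
The metric pulls back to $|d\zeta/\zeta|$, so the $\phi_i$ are equicontinuous on the annulus.

Any limit of a subsequence respects the gluing for $T$.
It therefore descends to a continuous map on the sphere of $T$ that is holomorphic off the tree, and so everywhere by Morera's theorem.
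Having a single simple pole, it is the normalized uniformizing map for $T$.
Thus the $z_a$ depend continuously on the tree.

For $k=2$ we use a different map.
A tree that is a path is laid out isometrically on a line.
For a star with edge lengths $x,y,z$, we put the leaves at the vertices of a triangle with sides $x+y$, $y+z$, $z+x$, oriented according to the cyclic order, and the center at the incenter.
As $z\to0$ this configuration tends to that of the path with edge lengths $x,y$.
The map is clearly injective and semi-algebraic, and satisfies (1) and (2).
\end{proof}

From now on we regard $\T$ as a subset of $\CP^k$.
Let $Y_N\subset\CP^d$ be the preimage of $\CP^k$ under the map that raises all coordinates to the $N$th power.
So its points have homogeneous coordinates $w_{ab}=w_{ba}$, with $w_{ab}^N=z_a-z_b$ for $a<b$.
For $k=2$ these covers were studied by Hirzebruch \cite{Hi}.
Let $\pi\:Y_N\to\CP^k$ be the projection, and put $U_N=\pi^{-1}(U)$ and $\T_N=\pi^{-1}(\T)$.

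On a closed simplex of $\T$, the difference $z_a-z_b$ vanishes exactly on a face (possibly empty).
The complement of that face is convex, so every branch of $(z_a-z_b)^{1/N}$ extends continuously over the closed simplex.
Hence $\T_N$ is made up of simplexes that project homeomorphically onto those of $\T$.
By \eqref{count} it has $k!\binom{2k+1}kN^d$ simplexes of dimension $k$.
The lower-dimensional ones lie over the hyperplanes, so there are $O(N^{d-1})$ of them.

\begin{example}
For $k=1$, $Y_N$ is the Fermat curve, and $\T_N$ is the complete tripartite graph $K_{N,N,N}$, which triangulates it.
\end{example}

\begin{lemma}\label{simple}
For all large $N$, distinct $k$-simplexes of $\T_N$ have distinct sets of vertices.
\end{lemma}

\begin{proof}
Let $\sigma$ be a $k$-simplex of $\T_N$ over a planar tree $T$.
We choose the coordinates $z_a$ and $w_{ab}$ continuously on $\sigma$, and name the vertices of $\sigma$ by the edges of $T$.
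The projections of these vertices are the cuts of $T$, so they determine $T$ as an abstract tree.

Let $e_a,e_b,e_c$ be edges joining a vertex of $T$ to its neighbors $a,b,c$.
The number
\[J=\frac{w_{ab}(e_b)}{w_{ab}(e_a)}\cdot\frac{w_{bc}(e_c)}{w_{bc}(e_b)}\cdot\frac{w_{ca}(e_a)}{w_{ca}(e_c)}\]
depends only on the points $e_a,e_b,e_c\in Y_N$.
Its argument is $\theta/N$, where $\theta$ is the sum of the increments of $\arg(z_a-z_b)$ along $[e_a,e_b]$, of $\arg(z_b-z_c)$ along $[e_b,e_c]$, and of $\arg(z_c-z_a)$ along $[e_c,e_a]$.
The number $\theta$ depends only on the triangle of $\T$ under $e_ae_be_c$.
We have $z_b=z_c$ at $e_a$, and similarly at $e_b$ and $e_c$, whence $J^N=(-1)^3$.
In particular $\theta\ne0$.
By Lemma \ref{strebel}(2), reversing the cyclic order of the three edges replaces $\theta$ by $-\theta$.
So if $N$ exceeds all the finitely many values of $|\theta|$, then $J$ detects this cyclic order.
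Thus the vertices of $\sigma$ determine $T$ as a planar tree.

Any other simplex over $T$ is obtained from $\sigma$ by multiplying the $w_{ab}$ by $N$th roots of unity $\xi_{ab}$.
It has the same vertex $e$ if and only if $\xi_{ab}$ takes the same value on all pairs $\{a,b\}$ separated by $e$.
Every pair is separated by some edge, and every two edges separate some common pair.
So if all the vertices are the same, then all the $\xi_{ab}$ are equal, and the simplex is $\sigma$.
\end{proof}

\begin{lemma}\label{betti}
$U_N$ is homotopy equivalent to a connected $k$-dimensional CW complex with $k!N^d+O(N^{d-1})$ cells of dimension $k$ and $O(N^{k+1})$ cells of dimension $1$.
\end{lemma}

\begin{proof}
Normalize $z_1=0$ and $z_2=1$.
Forgetting the points $z_{k+2},\dots,z_3$ one by one, together with the roots involving them, exhibits $U_N$ as an iterated fiber bundle.
For $j=1,\dots,k$, the fiber is a connected $N^{j+1}$-sheeted cover of the plane with $j+1$ punctures.
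It is homotopy equivalent to a wedge of $1+jN^{j+1}$ circles.
So $U_N$ is homotopy equivalent to a complex with as many cells of each dimension as the product of these wedges.
Finally, $\sum_{j=1}^k(j+1)=d$.
\end{proof}

\section{Proof of the upper bound}\label{upper}

In this section we show that
\begin{equation}\label{goal}
\limsup_{n\to\infty}\ \g(K_n^k)\Big/\binom n{k+1}\ \le\ 1\Big/\binom{2k+2}{k+1}.
\end{equation}
Together with Theorem \ref{t2} this proves Theorem \ref{t1}.
The case $k=1$ is covered by \cite{RY}.
For $k\ge2$ the variety $Y_N$ is singular at some vertices of $\T_N$, and resolving the singularities tears the complex apart.
We have to repair it using few handles.

\subsection*{The case $k\ge3$}

\begin{lemma}\label{block}
For each $\eps>0$ there exist a compact connected stably parallelizable $2k$-manifold $W$, a simplicial map $\phi\:P\to H$ between finite $k$-dimensional complexes, where $P$ is PL embedded in the interior of $W$, and a subcomplex $P'\subset P$ of dimension $\le k-1$, with the following properties.
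Let $m$ be the number of $k$-simplexes of $H$ and $e$ the number of $(k-1)$-simplexes of $P'$.
\begin{enumerate}
\item $b_k(W)\le(1+\eps)\,m\big/\binom{2k+1}k$ and $e\le\eps m$.
\item For each $k$-simplex $\sigma$ of $H$ there is a map $\alpha\:S^{k-1}\to P'\cap\phi^{-1}(\sigma)$, null-homotopic in $\phi^{-1}(\sigma)$, such that $\phi\alpha\:S^{k-1}\to\partial\sigma$ has degree $\pm1$.
\item The inclusion $P'\subset W$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: an open cover independent of $N$.}
For $x\in\CP^k$ let $O_x$ be a small ball about $x$ that misses the hyperplanes $z_a=z_b$ not containing $x$.
The ratios of those coordinates that do not vanish at $x$ have single-valued $N$th roots on $O_x$.
So $\pi^{-1}(O_x)$ splits into disjoint open sets, each containing exactly one point over $x$.

We choose a smaller open neighborhood $O'_x$ of $x$.
If $x\notin\T$, it is to miss $\T$.
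If $x\in\T$, pick a vertex $v_x$ whose barycentric coordinate at $x$ is at least $\frac1{k+1}$.
We require that for each $y\in O'_x\cap\T$ the smallest simplex containing $y$ contains $x$, the segment $[x,y]$ lies in $O_x$, and the coordinate of $v_x$ at $y$ exceeds $\frac1{k+2}$.
Lifting these segments, we get for every $N$:

\smallskip
$(*)$ {\it If $A\subset Y_N$ is connected and $\pi(A)$ lies in some $O'_x$, then some vertex of $\T_N$ has barycentric coordinate $>\frac1{k+2}$ at all points of $A\cap\T_N$.}
\smallskip

{\it Step 2: branched covers.}
Let $G$ be the quotient of the free abelian group on generators $e_{ab}$, $a<b$, by the sum of the generators.
Then $G\cong\Z^d$ is $H_1(U)$, with $e_{ab}$ the meridian of the hyperplane $z_a=z_b$.
If $U_\infty$ is the universal abelian cover of $U$, then $U_N=U_\infty/NG$.

Let $\bar U$ be obtained from $\CP^k$ by blowing up all intersections $F$ of these hyperplanes, in order of increasing dimension \cite{DP}.
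Then $D=\bar U\but U$ is a normal crossing divisor.
Its components $D_F$ meet only if the corresponding $F$'s are nested.
The meridian of $D_F$ is the sum of the $e_{ab}$ over the hyperplanes containing $F$.
So the meridians of the components through any point of $D$ are $0$--$1$ vectors with strictly nested nonempty proper supports, and hence form a part of a basis of $G$.
Consequently $U_N\to U$ extends to a branched cover $M_N\to\bar U$, locally of the form
$(x_1,\dots,x_k)\mapsto(x_1^N,\dots,x_j^N,x_{j+1},\dots,x_k)$, where $M_N$ is a closed oriented manifold.

Fix a smooth triangulation of $\bar U$ in which the components of $D$ are subcomplexes, so fine that the image in $\CP^k$ of each open vertex star lies in some $O'_x$.
We replace it by its barycentric subdivision.
It then lifts to a PL triangulation of $M_N$, in which the preimage $E_N$ of $D$ is a full subcomplex.
It also lifts to an infinite simplicial complex $M_\infty$, whose simplexes over a simplex $s$ correspond to the components of the preimage of $\st(s)\but D$ in $U_\infty$.
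Here $\st$ denotes the open star.
We have $M_N=M_\infty/NG$, and $U_\infty$ is the complement of the subcomplex $E_\infty$ lying over $D$.
The group $G$ acts freely on the simplexes outside $E_\infty$, and the stabilizer of a simplex of $E_\infty$ is a nonzero direct summand of $G$.

Each $\st(s)\but D$ has the homotopy type of a torus whose fundamental group injects in $G$.
So the components of its preimage in $U_\infty$ are contractible.
By the nerve theorem the inclusion $U_\infty\to M_\infty$ is a homotopy equivalence.
Since $U$ is an open subset of $\C^k$, it follows that the tangent microbundle of $M_N$ pulls back to a trivial one over $M_\infty$.

{\it Step 3: a large box.}
For a $k$-simplex $\sigma$ of $\T$ or $\T_N$, let $\sigma^\circ$ be the smaller simplex where all barycentric coordinates are $\ge\eta$.
We fix $\eta\in(0,\frac1{k+2})$ so small that, for each $k$-simplex $\sigma$ of $\T$, the sphere $\partial\sigma^\circ$ is covered by the open stars of the vertices of $D$.
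This is possible because the complement of these stars is a compact subset of $U$.

Choose a lift to $U_\infty$ of $\sigma^\circ$ for each $k$-simplex $\sigma$ of $\T$.
Let $\Phi$ be a finite subcomplex of $M_\infty$ that contains these lifts and satisfies $G\Phi=M_\infty$.
For a large $L$, let $B$ be the union of the translates of $\Phi$ by the elements of the box $\{1,\dots,L\}^d\subset G$.
The simplexes of $E_\infty$ have infinite stabilizers, so $B\cap E_\infty$ has $O(L^{d-1})$ simplexes.

For a suitable constant $c$, the chain complex of $(B,B\cap E_\infty)$ injects in that of $(M_{L+c},E_{L+c})$, with cokernel of rank $O(L^{d-1})$.
By Lefschetz duality $b_k(M_{L+c},E_{L+c})=b_k(U_{L+c})$.
So Lemma \ref{betti} gives
\[b_k(B)\le k!L^d+O(L^{d-1}).\]

Now take $N>L$ so large that Lemma \ref{simple} applies and $B$ injects in $M_N$.
Let $W'$ be a regular neighborhood of $B$ in $M_N$.
By Step 2 its tangent microbundle is trivial, so it is smoothable as a parallelizable manifold.
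The translates of the chosen lifts by the box project to sets $\sigma^\circ\subset U_N$ for
\[m=k!\tbinom{2k+1}kL^d\]
distinct $k$-simplexes $\sigma$ of $\T_N$.
Let $H$ be the abstract simplicial complex generated by their vertex sets.
By Lemma \ref{simple} its $k$-simplexes can be identified with these $\sigma$.

{\it Step 4: the map $\phi$.}
For each such $\sigma$ let $C_\sigma\subset B$ be the smallest subcomplex of $M_N$ containing $\sigma^\circ$.
Its vertices are those $u$ for which $\st(u)$ meets $\sigma^\circ$.
The set $\st(u)\but E_N\subset U_N$ is connected, and we let $\phi(u)$ be a vertex provided for it by $(*)$.
Then $\phi(u)$ is a vertex of $\sigma$ whenever $u\in C_\sigma$.
So we get a simplicial map $\phi\:P\to H$, where $P$ is the $k$-skeleton of $\bigcup C_\sigma$.
Let $P'$ be the $(k-1)$-skeleton of $P\cap E_N$.
Then $e=O(L^{d-1})$.

By the choice of $\eta$ and since $E_N$ is full, the inclusion of $\partial\sigma^\circ$ in $C_\sigma$ has a simplicial approximation $\alpha\:\partial\sigma^\circ\to P'\cap C_\sigma$.
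It is null-homotopic in $C_\sigma$, hence in the $k$-skeleton of $C_\sigma$, which lies in $\phi^{-1}(\sigma)$.
Let $y$ lie in the facet of $\sigma^\circ$ where the coordinate of a vertex $v$ equals $\eta$.
Then $\alpha(y)$ lies in a simplex all of whose vertices $u$ satisfy $y\in\st(u)$, and so $\phi(u)\ne v$ by $(*)$.
Thus $\phi\alpha$ sends each facet of $\sigma^\circ$ into the corresponding facet of $\sigma$, and has degree $1$.
This proves (2).

{\it Step 5: surgery.}
We perform framed surgeries on $W'$ along spheres of dimensions $\le k-1$ (see \cite{KM}).
By general position these spheres can be taken disjoint from $P$.
First we make the manifold $(k-2)$-connected, using spheres of dimensions $\le k-2$; this does not change $b_k$.
The inclusion of $P'$ now factors, up to homotopy, through a wedge of $e$ spheres $S^{k-1}$.
We kill these by $e$ more surgeries, each of which increases $b_k$ by at most $2$, and call the result $W$.
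The inclusion of $P'$ is null-homotopic in the trace of these surgeries.
The trace is obtained from $W$ by attaching $(k+1)$-cells, so (3) holds.
Finally, $b_k(W)\le k!L^d+O(L^{d-1})$, so (1) holds for large $L$.
\end{proof}

\begin{proof}[Proof of \eqref{goal} for $k\ge3$]
Fix $\eps$ and the objects given by Lemma \ref{block}.
By Theorem \ref{packing}, $K_n^k$ contains copies $H_1,\dots,H_t$ of $H$ without common $k$-simplexes, leaving $r=o(n^{k+1})$ of the $k$-simplexes uncovered.
We may assume that $t$ is even.
Let $K'\subset K_n^k$ be the union of the $(k-1)$-skeleton and the uncovered simplexes.

Take copies $\phi_j\:P_j\to H_j$ of $\phi$.
Let $Z$ be the union of $K'$, the disjoint complexes $P_j$, and the simplicial mapping cylinders of the maps $\phi_j\:P'_j\to K'$.%
\footnote{Order the vertices of $P'_j$. The cylinder is generated by the sets $\{u_0,\dots,u_i,\phi_j(u_i),\dots,\phi_j(u_l)\}$, where $u_0<\dots<u_l$ span a simplex of $P'_j$ and $0\le i\le l$.}
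It has at most $tke+r$ simplexes of dimension $k$ outside the $P_j$.
The $\phi_j$ and the inclusion of $K'$ extend to a simplicial map $\psi\:Z\to K_n^k$.
By property (2), the boundary of each covered $k$-simplex $\sigma$ is null-homotopic in $\psi^{-1}(\sigma)$.
So the inclusion $K'\subset Z$ extends to a map $K_n^k\to Z$ that sends every simplex $\sigma$ into $\psi^{-1}(\sigma)$.
This map is an almost embedding.

Let $M$ be the connected sum of $t/2$ copies of $W\#(-W)$.
It contains the $P_j$ disjointly.
By property (3) their inclusion extends to a map $Z\to M$ that is constant on $K'$.
By Lemma \ref{norman}, $Z$ embeds in $M\#W_{tke+r}$, and so $K_n^k$ almost embeds there.
The intersection form of $W\#(-W)$ vanishes on the diagonal subgroup, which has corank $b_k(W)$.
Hence Corollary \ref{standard} gives
\[\g(K_n^k)\le\frac t2\,b_k(W)+tke+r\le\bigg(\frac{1+\eps}{2\binom{2k+1}k}+k\eps\bigg)\binom n{k+1}+o(n^{k+1}),\]
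where we used $tm\le\binom n{k+1}$.
Since $2\binom{2k+1}k=\binom{2k+2}{k+1}$ and $\eps$ is arbitrary, \eqref{goal} follows.
\end{proof}

\subsection*{The case $k=2$}

Here Theorem \ref{complete} is not available, but the singularities of $Y_N$ are isolated and can be treated directly.
We use the semi-algebraic embedding of $\T$.
Now $d=5$, and $\T_N$ has $20N^5$ triangles and $O(N^4)$ edges.
We will use that homeomorphic $2$-polyhedra are PL homeomorphic.

\begin{lemma}\label{four}
For even $N$, $\T_N$ PL embeds in a closed simply connected spin $4$-manifold $M$ with $b_2(M)=2N^5+O(N^4)$.
\end{lemma}

\begin{proof}
The surface $Y_N$ is the intersection of three hypersurfaces of degree $N$ in $\CP^5$.
It is singular only at the $4N^2$ points over the four triple points of the arrangement.
Near each of these it is the affine cone over the Fermat curve $C$ of degree $N$.
Blowing them up gives a smooth surface $\hat Y$.
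By adjunction, its canonical class is $3N-6$ times the hyperplane class plus $2-N$ times the sum of the exceptional curves.
So $\hat Y$ is spin.
Since $\chi(U)=2$ and $\chi(C)=O(N^2)$, we have $\chi(\hat Y)=2N^5+O(N^4)$.

Remove from $Y_N$ small open conical neighborhoods of the singular points, in which $\T_N$ is conical too.
Triangulate the remainder semi-algebraically, with its part of $\T_N$ as a subcomplex.
Gluing in the appropriate disk bundles $Q$ over $C$, we get a PL (hence smoothable) manifold homeomorphic to $\hat Y$.

Each $Q$ has one $0$-handle, $b_1(C)=O(N^2)$ handles of index $1$, and one $2$-handle.
Surgery on circles running through the $1$-handles, with framings that preserve the spin structure, turns $Q$ into a manifold $Q'$ that has the same boundary and consists of a ball and $2$-handles.
A graph in $\partial Q'$ can be isotoped off the belt circles of the $2$-handles and then into the boundary of the ball.
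So the cone over it properly embeds in $Q'$.
In this way $\T_N$ embeds in the manifold obtained by replacing each $Q$ with $Q'$.

The fundamental group of this manifold is a quotient of $\pi_1(\hat Y)$, and hence of $\pi_1(U_N)$.
By Lemma \ref{betti} it can be killed by $O(N^3)$ further spin surgeries on circles, which we choose disjoint from $\T_N$.
We have performed $O(N^4)$ surgeries in all, each adding $2$ to the Euler characteristic.
\end{proof}

\begin{lemma}\label{zip}
Let $P$ be a complex made up of triangles (multiple edges are allowed), PL embedded in a closed simply connected $4$-manifold $M$.

(a) Identifying two non-adjacent vertices of $P$ gives a complex that embeds in $M$.

(b) Identifying two edges with the same endpoints gives a complex that embeds in $M\#W_2$.
\end{lemma}

\begin{proof}
If $A$ is a collapsible subpolyhedron of a polyhedron $X\subset M$, then $X/A$ embeds in $M$.
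Indeed, a regular neighborhood of $A$ is a ball, and we can replace the part of $X$ inside it by a cone.
To get (a), apply this to an arc joining the two vertices and otherwise disjoint from $P$.

In (b), generic points of the two edges have disjoint neighborhoods $B_1\x I$ and $B_2\x I$, where $B_i$ is a $3$-ball, that meet $P$ in the product of $I$ and a cone over a finite subset of $\partial B_i$.
We direct both factors $I$ towards the same endpoint.
Joining these neighborhoods by a thin tube disjoint from $P$, we get a ball $B\x I$, where $B$ is the boundary connected sum of $B_1$ and $B_2$.
Inside $B\x[\frac13,\frac23]$ replace $P$ by the product of $[\frac13,\frac23]$ and the cone over the union of the two finite sets.
Inside each of the two remaining thirds of $B\x I$, replace it by the cone over the resulting graph in the boundary.

The effect on $P$ is to identify middle subarcs of the two edges.
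The rest of the two edges forms two disjoint loops.
Attach a disk to each loop, embed the result in $M\#W_2$ by Lemma \ref{norman}, and shrink both disks to points.
We obtain the required complex with the two end subarcs of the identified edge shrunk to points, and this shrinking does not change its topological type.
\end{proof}

\begin{proof}[Proof of \eqref{goal} for $k=2$]
Fix a large even $N$, let $M$ be given by Lemma \ref{four}, and let $b=b_2(M)$.
The intersection form of $M\#(-M)$ is even and has signature $0$, so it is that of $W_b$.
By Wall's theorem \cite{Wa}, $M\#(-M)\#W_s\cong W_{b+s}$ for some $s$.
By induction, the connected sum of $W_s$ and $j$ copies of $M\#(-M)$ is $W_{jb+s}$, with the same $s$ for all $j$.

Let $H$ be the simplicial complex generated by the vertex sets of the triangles of $\T_N$.
By Lemma \ref{simple} it has $20N^5$ triangles.
By Theorem \ref{packing}, an even number $t$ of copies of $H$ without common triangles cover all but $r=o(n^3)$ of the triangles of $K_n^2$.
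The disjoint union of $t$ copies of $\T_N$ embeds in $W_{tb/2+s}$.
The union of the copies of $H$ is obtained from it by identifying vertices and then identifying $t\cdot O(N^4)$ pairs of edges.
By Lemmas \ref{zip} and \ref{norman},
\[\g(K_n^2)\le\frac{tb}2+s+t\cdot O(N^4)+r\le\Big(\frac1{20}+O\big(\tfrac1N\big)\Big)\binom n3+o(n^3).\]
Letting $n\to\infty$ and then $N\to\infty$ proves \eqref{goal}.
\end{proof}

\section{Proof of the lower bound}\label{lower}

We now prove Theorem \ref{t2}.
For $k=1$ it is the classical consequence of Euler's formula, so let $k\ge2$.

Let $V_i$ be the vertex set of the $i$th factor of $K$.
Order all the vertices so that $V_1<\dots<V_r$, and let $f_0\:K\to\R^{2k}$ be the linear map that places them in this order on the moment curve.
Then $c_{f_0}(\sigma,\tau)=1\in\Z/2$ precisely when the vertices of $\sigma$ and $\tau$ alternate.
Since $K$ is $(k-1)$-connected and embeds in $M$, Lemma \ref{cocycle} gives classes $y_\sigma\in H_k(M;\Z/2)$ such that
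\begin{equation}\label{cob}
c_{f_0}(\sigma,\tau)+y_\sigma\cdot y_\tau\quad\text{is a coboundary.}
\end{equation}
We will evaluate \eqref{cob} on cycles with coefficients in a large field.

Split $\{1,\dots,2k+2\}$ into blocks $J_1,\dots,J_r$ of sizes $2k_i+2$.
Let $F$ be the field of rational functions over $\Z/2$ in indeterminates $p_{va}$, where $v\in V_i$ and $a\in J_i$ for some $i$.
Let $p_v\in F^{2k+2}$ be the vector with these coordinates, and with zeros in the other blocks.
For a simplex $\sigma$ put $p_\sigma=\bigwedge_{v\in\sigma}p_v$.
For $k$-simplexes $\sigma$ and $\tau$ we regard $p_\sigma\wedge p_\tau$ as an element of $F$; it vanishes unless $\sigma$ and $\tau$ are disjoint.

Let $S_i$ be the space of all $(x_v)_{v\in V_i}$ with $\sum x_vp_v=0$; it has dimension $n_i-2k_i-2$.
Let $R$ be the space of polynomials on $S=S_1\oplus\dots\oplus S_r$ that are homogeneous of degree $k_i+1$ on each $S_i$.
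Then
\[\d_R:=\dim R=\prod_i\binom{n_i-k_i-2}{k_i+1}.\]
The monomials $x_\sigma=\prod_{v\in\sigma}x_v$, where $\sigma$ runs over the $k$-simplexes of $K$, span $R$.
Indeed, suppose that a monomial contains $x_v^2$, $v\in V_i$.
The vectors $p_u$, for those $u\in V_i$ that occur in it, are linearly independent.
So the relation $\sum x_up_u=0$ expresses $x_v$ through variables that do not occur, and substituting for one factor $x_v$ gives monomials with more distinct variables.

For $\omega$ in the dual space $R^*$ we write $\omega_\sigma=\omega(x_\sigma)$.
As $F$ is infinite, $R^*$ is spanned by the evaluations at points of $S$.
For every $(k-1)$-simplex $\rho$,
\begin{equation}\label{cycle}
\sum_{\sigma\supset\rho}\omega_\sigma\,p_\sigma=0.
\end{equation}
Indeed, for an evaluation the left hand side is $x_\rho\,p_\rho\wedge\sum_{v\in V_i}x_vp_v$, where $V_i$ is the set from which $\rho$ lacks a vertex.
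Summing over unordered pairs of disjoint $k$-simplexes, we define
\[Q(\omega)=\sum_{\{\sigma,\tau\}}c_{f_0}(\sigma,\tau)\,\omega_\sigma\omega_\tau\,p_\sigma\wedge p_\tau\ \in F.\]

\begin{lemma}\label{aniso}
If $Q(\omega)=0$, then $\omega=0$.
\end{lemma}

\begin{proof}
First, $Q$ is additive.
For $Q(\omega+\omega')-Q(\omega)-Q(\omega')$ is the sum, over all ordered pairs $(\sigma,\tau)$, of the terms $(f_0\sigma\cdot f_1\tau)\,\omega_\sigma\omega'_\tau\,p_\sigma\wedge p_\tau$, where $f_1$ is a small generic translate of $f_0$.
By \eqref{cycle} this is a sum of intersection numbers of pairs of $k$-cycles in $\R^{2k}$ with coefficients in $F$, so it vanishes.

Next let $\omega$ be the evaluation at $x\in S$, and put $q_v=x_vp_v$.
Every set $A$ of vertices that meets each $V_i$ in $2k_i+2$ elements splits uniquely into an alternating pair of $k$-simplexes of $K$.
So $Q(\omega)=\sum_A\bigwedge_{v\in A}q_v$.
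By the minor summation formula \cite{Ste}, the sum of the maximal minors of the matrix $(q_{va})_{v\in V_i,\,a\in J_i}$ is the Pfaffian of the alternating matrix with entries $\sum_{u<v}(q_{ua}q_{vb}-q_{ub}q_{va})$.
In characteristic $2$, since $\sum_{v\in V_i}q_v=0$, for $a\ne b$ this entry equals
\[\sum_{u\ne v}q_{ua}q_{vb}=\sum_{v\in V_i}x_v^2\,p_{va}p_{vb}.\]
Expanding the product of these Pfaffians, we get $Q(\omega)=\sum_\mu\mu\,P_\mu(x)^2$.
Here $\mu$ runs over distinct square-free monomials in the $p_{va}$, and $P_\mu\in R$ does not depend on $x$.
If $\mu$ involves each vertex of a $k$-simplex $\sigma$ exactly twice and each index $a$ once, then it comes from a single term of the expansion, and $P_\mu=x_\sigma$.

By additivity, and since $Q(\lambda\omega)=\lambda^2Q(\omega)$, the formula $Q(\omega)=\sum_\mu\mu\,\omega(P_\mu)^2$ holds for all $\omega\in R^*$.
The square-free monomials are linearly independent over the subfield of squares of $F$.
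So $Q(\omega)=0$ implies $\omega_\sigma=0$ for all $\sigma$, whence $\omega=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By \eqref{cycle}, the chain $\sum_{\{\sigma,\tau\}}(\omega_\sigma\omega_\tau\,p_\sigma\wedge p_\tau)\,\{\sigma,\tau\}$ is a cycle in the quotient of the deleted product by the involution.
So \eqref{cob} vanishes on it, that is,
\[Q(\omega)=\sum_{\{\sigma,\tau\}}(y_\sigma\cdot y_\tau)\,\omega_\sigma\omega_\tau\,p_\sigma\wedge p_\tau.\]
Let $p_\sigma^I$ be the coordinates of $p_\sigma$.
They vanish unless the set $I\subset\{1,\dots,2k+2\}$ contains exactly half of each block.
Let $\mathcal I$ be the collection of such sets $I$ that contain $1$, and let $I^c$ denote the complement of $I$.
Then
\[p_\sigma\wedge p_\tau=\sum_{I\in\mathcal I}\big(p_\sigma^Ip_\tau^{I^c}+p_\tau^Ip_\sigma^{I^c}\big)
\qquad\text{and}\qquad\sum_{I\in\mathcal I}p_\sigma^Ip_\sigma^{I^c}=0.\]
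The second identity holds because the contraction of the decomposable $(k+1)$-vector $p_\sigma$ with the first coordinate functional has zero exterior product with $p_\sigma$.
Therefore
\[Q(\omega)=\sum_{I\in\mathcal I}\eta_I(\omega)\cdot\eta_{I^c}(\omega),\qquad\text{where}\quad
\eta_I(\omega)=\sum_\sigma\omega_\sigma\,p_\sigma^I\,y_\sigma\in H_k(M;F).\]
By Lemma \ref{aniso}, the linear map $R^*\to H_k(M;F)^{\mathcal I}$ with components $\eta_I$ is injective.
Comparing dimensions, we get
\[\prod_i\binom{n_i-k_i-2}{k_i+1}\le\frac12\prod_i\binom{2k_i+2}{k_i+1}\cdot b_k(M;\Z/2).\qedhere\]
\end{proof}

\end{document}
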